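\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\EL}{{\rm EL}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\ee}{\mathbf e}
\newcommand{\half}{\tfrac12}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Torsion free counterexamples to Connes' conjecture]
{Torsion free counterexamples to Connes' rigidity conjecture}
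\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Connes' rigidity conjecture fails for torsion free groups, already for two lattices in $\R^4\rtimes \Sp_4(\R)$. We also construct infinitely many pairwise non-isomorphic, torsion free, icc, property (T) groups that all have the same reduced $C^*$-algebra and the same von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

Murray and von Neumann \cite{MvN43} attached to every countable group $G$ the von Neumann algebra $\cL(G)$ generated by its left regular representation. It is a II$_1$ factor exactly when $G$ is non-trivial and \emph{icc}, that is, when all its non-trivial conjugacy classes are infinite. How much of $G$ survives in $\cL(G)$, or in the reduced $C^*$-algebra $C^*_r(G)$, is one of the oldest questions of the subject. For amenable icc groups almost nothing survives in $\cL(G)$, since by Connes' theorem \cite{Co76} they all give the same factor.

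Groups with Kazhdan's property (T) lie at the other extreme. Connes proved that their factors have countable outer automorphism group and countable fundamental group \cite{Co80}. He then conjectured that two icc property (T) groups with isomorphic von Neumann algebras are isomorphic \cite{Co82}. Much of the later work on group factors was guided by this conjecture. Popa showed that $G\mapsto\cL(G)$ is at most countable-to-one on this class \cite{Po07}, and his deformation/rigidity theory led Ioana, Popa and Vaes to the first icc groups that are determined by their von Neumann algebras \cite{IPV10}. Further examples were found in \cite{BV12,CI17,CD-AD20,CD-AD21}, and the first ones with property (T) in \cite{CIOS21}. A rigidity theorem for property (T) lattices in semisimple groups was recently announced in \cite{OAI26b}.

We use the terminology of Chifan, Diaz-Arias and Drimbe \cite{CD-AD21}. A character $\eta:G\to\T$ and a group isomorphism $\delta:G\to H$ give a \emph{group-like} $\ast$-isomorphism $\Psi_{\eta,\delta}:\cL(G)\to\cL(H)$, which sends the canonical unitary of $g$ to $\eta(g)$ times that of $\delta(g)$. The group $G$ is \emph{abstractly $W^*$-superrigid} if $\cL(G)\cong\cL(H)$ forces $G\cong H$, and \emph{abstractly $C^*$-superrigid} if $C^*_r(G)\cong C^*_r(H)$ forces $G\cong H$.

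Connes' conjecture was disproved in 2026 by OpenAI \cite{OAI26a} and by Zhou \cite{Zh26}. The construction in \cite{OAI26a} is based on the carries in binary addition, and it produces an infinite family of commensurable groups with the same factor. To the best of our knowledge, all counterexamples in the literature contain torsion. Torsion is the oldest source of non-rigidity for group algebras, as the pair $\Z/4\Z$ and $(\Z/2\Z)^2$ shows, and its absence is an essential hypothesis in several superrigidity theorems, including those of \cite{CD-AD21}. It is therefore natural to ask whether the conjecture survives for torsion free groups.

Our first main result shows that it does not. The counterexamples are classical arithmetic groups. Let $\omega$ be the standard symplectic form on $\Z^{2n}$, let $x_1,y_1,\dots,x_n,y_n$ be a symplectic basis, and put $q(\sum_i a_ix_i+b_iy_i)=\sum_i a_ib_i$.

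\begin{main}\label{Main:lattices}
Let $n\geq 2$ and let $\Gamma\leqslant \Sp_{2n}(\Z)$ be a subgroup containing a principal congruence subgroup of odd level. Let $G=\Z^{2n}\rtimes\Gamma$ and
\[
H=\big\{(s,\gamma)\in \half\Z^{2n}\rtimes\Gamma \,:\, q(\gamma^{-1}w)\equiv q(w)+\omega(2s,w) \ {\rm mod}\ 2 \text{ for all } w\in\Z^{2n}\big\}.
\]

Then $G$ and $H$ are non-isomorphic, icc, property (T) groups, and $\cL(G)\cong\cL(H)$. Both groups are torsion free whenever $\Gamma$ is, for instance when $\Gamma$ is the principal congruence subgroup of level $3$.

In particular, Connes' rigidity conjecture fails for torsion free groups.
\end{main}

The groups $G$ and $H$ are lattices in the connected Lie group $\R^{2n}\rtimes\Sp_{2n}(\R)$, so they are linear and finitely presented. Taking $\Gamma=\Sp_{2n}(\Z)$, we also see that $\Z^{2n}\rtimes\Sp_{2n}(\Z)$ is not abstractly $W^*$-superrigid.

The isomorphism comes from the topology of the torus. The group $H$ is a non-split extension of $\Gamma$ by $\Z^{2n}$. It is the group that acts on the theta line bundle over $\T^{2n}$, with $\Z^{2n}$ acting by multiplication by characters. This bundle has no continuous section of modulus one, but it has a Borel one, and such a section turns $H$ into a group of unitaries of $\cL(G)$. The same argument applies to any group with a normal symplectic lattice.

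\begin{main}\label{Main:twist}
Let $G$ be a countable group with a normal subgroup $\Z^{2n}$ on which it acts by symplectic transformations. Let $G^\omega$ be the twisted group of Definition \ref{def:twist}.

Then there is a trace preserving $\ast$-isomorphism $\cL(G^\omega)\cong\cL(G)$. Moreover, $C^*_r(G^\omega)$ is isomorphic to a full corner of a matrix algebra over $C^*_r(G)$.
\end{main}

The action of $H$ on theta functions is a form of the classical theta transformation law \cite{Mu83}. The passage from $G$ to $G^\omega$ is analogous to the construction of isocategorical finite groups by Etingof and Gelaki \cite{EG01}, which also changes an extension class by means of an invariant alternating form on the dual of an abelian normal subgroup. The new point is that, for a lattice, the class that gets added is non-zero in group cohomology but vanishes in the measurable cohomology of the dual torus.

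We next turn to $C^*$-superrigidity. The first torsion free groups that are not abstractly $C^*$-superrigid were found very recently by Curda, Hua and Slutsky \cite{CHS26}; see also \cite{ELN26}. Those groups are free products, and so they do not have property (T). Our third result shows that the two assumptions together still do not suffice, even up to finite ambiguity.

\begin{main}\label{Main:C*}
There is a sequence $(G_k)_{k\geq0}$ of pairwise non-isomorphic, torsion free, icc, property (T) subgroups of $\SL_9(\Q[t])$ such that, for all $k$ and $l$, there is a trace preserving $\ast$-isomorphism $C^*_r(G_k)\cong C^*_r(G_l)$.

In particular, the II$_1$ factors $\cL(G_k)$ are all isomorphic, and none of the groups $G_k$ is abstractly $W^*$-superrigid or abstractly $C^*$-superrigid.
\end{main}

By Popa's result quoted above, no such family can be uncountable. To prove Theorem \ref{Main:C*} we enlarge the group so that the theta bundle becomes trivial over the reduced $C^*$-algebra. The Morita equivalence of Theorem \ref{Main:twist} then becomes an isomorphism.

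We end with automorphisms. A strengthening of Connes' conjecture, going back to a problem of Jones \cite{Jo00} and stated in \cite{Po07}, predicts that every automorphism of an icc property (T) group factor is group-like up to an inner one. The square of the theta bundle shows that this also fails without torsion.

\begin{main}\label{Main:out}
Let $n\geq2$, let $\Gamma\leqslant\Sp_{2n}(\Z)$ be any finite index subgroup, and let $G=\Z^{2n}\rtimes\Gamma$.

Then $\cL(G)$ has an automorphism $\Phi$ such that no power $\Phi^k$ with $k\neq0$ is of the form $\ad(u)\circ\Psi_{\eta,\delta}$ with $u$ a unitary in $\cL(G)$.
\end{main}

As in \cite{OAI26a}, the groups in each of our families are commensurable. They also have infinite abelian normal subgroups. We do not know whether there are torsion free counterexamples to Connes' conjecture that are not commensurable, or that have trivial amenable radical.

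\section{Preliminaries on arithmetic groups and group algebras}

\subsection{Notation} We write $\{u_g\,:\,g\in G\}$ for the canonical unitaries of $\cL(G)$ and $\tau$ for its canonical trace. If $\pi$ is a homomorphism from a countable group $H$ to the unitary group of $\cL(G)$ with $\tau(\pi(h))=0$ for all $h\neq1$, then $\pi$ extends to a trace preserving embedding of $\cL(H)$ into $\cL(G)$. Tensor products of $C^*$-algebras are minimal, and $\ee(r)=\exp(2\pi i r)$.

Throughout, $W=\Z^{2n}$, $V=\R^{2n}$ and $X=V/W$. The form $\omega$ is normalized by $\omega(x_i,y_j)=\delta_{ij}$ and $\omega(x_i,x_j)=\omega(y_i,y_j)=0$. The function $q$ satisfies
\begin{equation}\label{eq:q}
q(v+w)\equiv q(v)+q(w)+\omega(v,w)\ {\rm mod}\ 2\quad\text{for all } v,w\in W.
\end{equation}
For $s\in V$ we define $\chi_s:V\to\T$ by $\chi_s(x)=\ee(\omega(s,x))$. Then $\chi_s\circ\gamma^{-1}=\chi_{\gamma s}$ for $\gamma\in\Sp_{2n}(\Z)$. Hence $V\rtimes\Sp_{2n}(\Z)$ acts on functions $F:V\to\mathbb C$ by
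\[
(s,\gamma)\cdot F=\chi_s\,(F\circ\gamma^{-1}).
\]
Functions on $X$ are regarded as $W$-periodic functions on $V$. Since $\omega$ is unimodular, $u_w\mapsto\chi_w$ identifies $\cL(W)$ with $L^\infty(X)$ and $C^*_r(W)$ with $C(X)$.

\subsection{Property (T) and normal subgroups} We will use the following known results. Here $\EL_m(R)$ is the group generated by the elementary $m\times m$ matrices over a ring $R$.

\begin{theorem}\label{Th:T} The following hold:
\begin{enumerate}
\item Property (T) passes to quotients, extensions and lattices, and is a commensurability invariant. Discrete groups with property (T) have finite abelianization \cite[Chapter 1]{BHV08}.
\item For $n\geq2$, the group $\R^{2n}\rtimes\Sp_{2n}(\R)$ has property (T) \cite[Section 1.5]{BHV08}.
\item Let $R=\Z[t]$. Then $\EL_m(R)$ has property (T) for $m\geq3$ \cite{Sh06,EJ10}, and the pair $(R^2\rtimes\EL_2(R),R^2)$ has relative property (T) \cite{Sh99}.
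\item Let $A$ be a central subgroup of a countable group $K$. If $K/A$ has property (T) and $K$ has finite abelianization, then $K$ has property (T) \cite[Theorem 1.7.11]{BHV08}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:dense}
Let $\Lambda$ be a finite index subgroup of $\Sp_{2n}(\Z)$ or of $\EL_4(\Z[t])$. Then every nilpotent normal subgroup of $\Lambda$, and every finite conjugacy class of $\Lambda$, consists of scalar matrices of finite order.
\end{lemma}

{\it Proof.} Every finite index subgroup of $\Lambda$ contains a non-trivial element of each root subgroup. It is therefore Zariski dense in the connected almost simple group $\Sp_{2n}$, respectively $\SL_4$. The Zariski closure of a nilpotent normal subgroup of $\Lambda$ is nilpotent and normal, hence central. An element with finite conjugacy class has a Zariski dense centralizer, hence is central as well.
\hfill$\blacksquare$

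\subsection{The Jiang--Su algebra} Let $\cZ$ be the Jiang--Su algebra \cite{JS99}. The following facts are needed only for Theorem \ref{Main:C*}.

\begin{theorem}\label{Th:Z} The following hold:
\begin{enumerate}
\item $\cZ\otimes\cZ\cong\cZ$ \cite{JS99}.
\item $\cZ$ embeds unitally into $C^*_r(\F_\infty)$, and hence into $C^*_r(\F_2)$ \cite[Section 6.3]{Ro12}.
\item If $D$ is a unital $C^*$-algebra, then every unitary of $D\otimes\cZ$ with trivial $K_1$-class is connected to $1$ by a norm continuous path of unitaries of $D\otimes\cZ$ (\cite{Ji97}; see also \cite[Section 4]{CGSTW23}).
\end{enumerate}
\end{theorem}

\section{A class of extensions of symplectic groups}

In this section we introduce the extension behind all our examples. We show that it splits in the measurable sense (Lemma \ref{L:cocycle}) but not algebraically (Proposition \ref{P:nonsplit}).

The group $\half W\rtimes\Sp_{2n}(\Z)$ acts on functions $f:W\to\Z/2\Z$ by $f\mapsto f\circ\gamma^{-1}+\omega(2s,\cdot)$. Let $E$ be the stabilizer of $q$ modulo $2$, that is,
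\[
E=\big\{(s,\gamma)\in\half W\rtimes\Sp_{2n}(\Z)\,:\, q(\gamma^{-1}w)\equiv q(w)+\omega(2s,w)\ {\rm mod}\ 2\text{ for all }w\in W\big\}.
\]
By \eqref{eq:q}, the function $q\circ\gamma^{-1}-q$ is additive modulo $2$. As $\omega$ is unimodular, it equals $\omega(b_\gamma,\cdot)$ modulo $2$ for some $b_\gamma\in W$, which is unique modulo $2W$. Thus $(s,\gamma)\in E$ if and only if $s\in\half b_\gamma+W$, and we have an exact sequence
\[
1\to W\to E\to\Sp_{2n}(\Z)\to1.
\]

\begin{definition}
For $w\in W$ and $x\in V$ let $j(w,x)=(-1)^{q(w)}\ee(\half\omega(w,x))$. A \emph{theta function} is a Borel function $F:V\to\mathbb C$ such that
\begin{equation}\label{eq:theta}
F(x+w)=j(w,x)F(x)\quad\text{for all }w\in W,\ x\in V.
\end{equation}
\end{definition}

Relation \eqref{eq:q} gives $j(v+w,x)=j(v,x+w)j(w,x)$. Hence every Borel function on a Borel fundamental domain for $W$ extends uniquely to a theta function. We fix the theta function $\sigma$ that equals $1$ on $[0,1)^{2n}$. It has modulus one everywhere. Note also that if $F$ and $F'$ are theta functions, then $\overline FF'$ is a function on $X$.

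\begin{lemma}\label{L:cocycle}
The group $E$ maps theta functions to theta functions. For $h\in E$, the function $z_h=\overline\sigma\,(h\cdot\sigma)$ is a unitary of $L^\infty(X)$. For all $h=(s,\gamma)\in E$, $h'\in E$ and $w\in W$ we have
\begin{equation}\label{eq:z}
z_{hh'}=z_h\,(z_{h'}\circ\gamma^{-1})\quad\text{and}\quad z_{(w,1)}=\chi_w.
\end{equation}
\end{lemma}

{\it Proof.} Let $F$ be a theta function and $F'=(s,\gamma)\cdot F$. Then
\[
F'(x+w)=\ee(\omega(s,w))\,j(\gamma^{-1}w,\gamma^{-1}x)\,F'(x)=(-1)^{\omega(2s,w)+q(\gamma^{-1}w)}\,\ee(\half\omega(w,x))\,F'(x).
\]
The right side is $j(w,x)F'(x)$ when $(s,\gamma)\in E$. This proves the first two assertions. Since $h'\cdot\sigma=z_{h'}\sigma$, we get
\[
(hh')\cdot\sigma=(z_{h'}\circ\gamma^{-1})(h\cdot\sigma)=(z_{h'}\circ\gamma^{-1})z_h\sigma,
\]
which is the first relation in \eqref{eq:z}. The second one is clear.
\hfill$\blacksquare$

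The next result is probably folklore. We give a direct proof, since we need it for congruence subgroups.

\begin{proposition}\label{P:nonsplit}
Let $n\geq2$ and let $\Gamma\leqslant\Sp_{2n}(\Z)$ contain the principal congruence subgroup of odd level $m$. Then $E$ does not split over $\Gamma$. In other words, there is no map $s:\Gamma\to\half W$ such that
\[
s(\gamma\gamma')=s(\gamma)+\gamma s(\gamma')\quad\text{and}\quad s(\gamma)\in\half b_\gamma+W\quad\text{for all }\gamma,\gamma'\in\Gamma.
\]
\end{proposition}

{\it Proof.} Assume that such a map $s$ exists. For $0\neq v\in W$ consider the transvection $T_v\in\Gamma$ given by $T_v(x)=x+m\,\omega(v,x)v$.

{\bf Claim 1.} There is $\lambda(v)\in\R$ such that $s(T_v)=\lambda(v)v$.

{\it Proof of Claim 1.} Let $v'\in W$ be linearly independent from $v$, with $\omega(v,v')=0$. Then $T_v$ and $T_{v'}$ commute, so the cocycle identity gives $(T_v-1)s(T_{v'})=(T_{v'}-1)s(T_v)$. The left side lies in $\R v$ and the right side lies in $\R v'$. Hence both vanish, and $\omega(v',s(T_v))=0$. Since $n\geq2$, these vectors $v'$ span the hyperplane $v^\perp$. Therefore $s(T_v)\in(v^{\perp})^\perp=\R v$.
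\hfill$\square$

{\bf Claim 2.} If $v$ is primitive and $q(v)$ is even, then $2\lambda(v)$ is an odd integer.

{\it Proof of Claim 2.} Since $m$ is odd, \eqref{eq:q} shows that, for all $w\in W$,
\[
q(T_v^{-1}w)=q\big(w-m\,\omega(v,w)v\big)\equiv q(w)+\omega(v,w)\big(q(v)+1\big)\ {\rm mod}\ 2.
\]
Thus $b_{T_v}\in v+2W$, and so $2\lambda(v)v\in v+2W$. As $v$ is primitive, the claim follows.
\hfill$\square$

The four vectors $x_1$, $x_2$, $x_1+x_2$, $x_1-x_2$ are primitive and $q$ vanishes on them. They lie in the isotropic plane $\R x_1+\R x_2$. Their transvections fix this plane pointwise and satisfy
\[
T_{x_1+x_2}T_{x_1-x_2}=T_{x_1}^2T_{x_2}^2.
\]
Applying $s$ to this relation and using Claim 1, we obtain
\[
\lambda(x_1+x_2)(x_1+x_2)+\lambda(x_1-x_2)(x_1-x_2)=2\lambda(x_1)x_1+2\lambda(x_2)x_2.
\]
Adding the coefficients of $x_1$ and $x_2$ gives $2\lambda(x_1+x_2)=2\lambda(x_1)+2\lambda(x_2)$. By Claim 2 the left side is odd and the right side is even, a contradiction.
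\hfill$\blacksquare$

\section{A twisting technique for normal lattices}

In this section we prove Theorem \ref{Main:twist}. Let $G$ be a countable group containing $W$ as a normal subgroup. Assume that the conjugation action $\rho:G\to{\rm GL}(W)$ takes values in $\Sp_{2n}(\Z)$. Inside $\cL(G)$ we then have
\begin{equation}\label{eq:cov}
u_gfu_g^*=f\circ\rho(g)^{-1}\quad\text{for all }g\in G,\ f\in L^\infty(X).
\end{equation}

\begin{definition}\label{def:twist}
Let $\widetilde G=\{(s,g)\in\half W\rtimes_\rho G\,:\,(s,\rho(g))\in E\}$. It contains $D=\{(w,w^{-1})\,:\,w\in W\}$ as a normal subgroup. The \emph{twist of $G$ along $W$} is the group $G^\omega=\widetilde G/D$.
\end{definition}

Like $G$, the group $G^\omega$ is an extension of $G/W$ by $W$. In our examples it has a more concrete form. Suppose that $G$ and $\half W$ lie in a common group, in which $G$ normalizes $\half W$ and $G\cap\half W=W$. Then $(s,g)\mapsto sg$ is a homomorphism on $\widetilde G$ with kernel $D$, and so
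\begin{equation}\label{eq:concrete}
G^\omega\cong\big\{sg\,:\,g\in G,\ s\in\half b_{\rho(g)}+W\big\}.
\end{equation}

\begin{theorem}\label{Th:W*}
The formula $\pi(s,g)=z_{(s,\rho(g))}u_g$ defines a trace preserving $\ast$-isomorphism $\Theta:\cL(G^\omega)\to\cL(G)$ that is the identity on $\cL(W)$.
\end{theorem}

{\it Proof.} By \eqref{eq:z} and \eqref{eq:cov}, $\pi$ is a homomorphism from $\widetilde G$ to the unitary group of $\cL(G)$. Since $\pi(w,w^{-1})=\chi_wu_w^*=1$, it factors through $G^\omega$.

Let $(s,g)\in\widetilde G\setminus D$. If $g\notin W$, then $\pi(s,g)\in\cL(W)u_g$ has trace zero. If $g\in W$, then $\rho(g)=1$, so $s\in W$ and $\pi(s,g)=u_{sg}$. This has trace zero as well, because $sg\neq1$. Hence $\pi$ extends to a trace preserving embedding $\Theta$, which is the identity on $\cL(W)$. For every $g\in G$, the range of $\Theta$ contains the product of $u_g$ with a unitary of $\cL(W)$. Therefore $\Theta$ is onto.
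\hfill$\blacksquare$

The map $\Theta$ need not respect the reduced $C^*$-algebras, since $\sigma$ is discontinuous. To describe its effect on them, choose continuous theta functions $F_1,\dots,F_r$ with $\sum_i|F_i|^2=1$. To obtain these, extend by \eqref{eq:theta} finitely many bump functions whose open supports are small and cover $X$, and then normalize. Define a column $Y$ and a projection $p$ by
\begin{equation}\label{eq:Y}
Y=(\overline{F_i}\sigma)_i\in M_{r,1}(L^\infty(X)),\qquad p=(\overline{F_i}F_l)_{i,l}\in M_r(C(X)).
\end{equation}
Then $Y^*Y=1$ and $YY^*=p$. The projection $p$ is full in $M_r(C^*_r(G))$, as its diagonal entries add up to $1$.

\begin{proposition}\label{P:corner}
We have $Y\,\Theta(C^*_r(G^\omega))\,Y^*=p\,M_r(C^*_r(G))\,p$.
\end{proposition}

{\it Proof.} Let $(s,g)\in\widetilde G$ and $h=(s,\rho(g))\in E$. Using \eqref{eq:cov}, we compute
\[
Y_i\,\pi(s,g)\,Y_l^*=\overline{F_i}\,(h\cdot F_l)\,u_g.
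\]
By Lemma \ref{L:cocycle}, $\overline{F_i}\,(h\cdot F_l)$ belongs to $C(X)$. This gives the inclusion from left to right.

For the converse it suffices to show that $Y_i^*u_gY_l\in\Theta(C^*_r(G^\omega))$ for all $g$, $i$ and $l$. Indeed, these elements span a dense subspace of $Y^*M_r(C^*_r(G))Y$. Choose $s$ with $(s,g)\in\widetilde G$, and let $h$ be as above. Then
\[
Y_i^*u_gY_l=F_i\,\overline{(h\cdot F_l)}\;\pi(s,g),
\]
and the first factor lies in $C(X)=\Theta(C^*_r(W))$.
\hfill$\blacksquare$

Theorem \ref{Th:W*} and Proposition \ref{P:corner} together prove Theorem \ref{Main:twist}.

\section{Failure of superrigidity for group von Neumann algebras}

{\bf Proof of Theorem \ref{Main:lattices}.} The group $H$ is the preimage of $\Gamma$ in $E$. By \eqref{eq:concrete} it is the twist of $G=W\rtimes\Gamma$ along $W$. Hence $\cL(G)\cong\cL(H)$ by Theorem \ref{Th:W*}.

Both groups have finite index in $\half W\rtimes\Sp_{2n}(\Z)$, so they have property (T) by Theorem \ref{Th:T}. Both are extensions of $\Gamma$ by $W$, with the standard action. In particular, they are torsion free when $\Gamma$ is, and the principal congruence subgroup of level $3$ is torsion free by Minkowski's lemma. They are also icc. Indeed, every non-zero element of $W$ has infinite $\Gamma$-orbit. An element lying over $\gamma\neq1$ has infinitely many conjugates under $W$, since $(1-\gamma)W$ is infinite.

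Next we check that $W$ is the largest abelian normal subgroup of each of the two groups. By Lemma \ref{L:dense}, the image in $\Gamma$ of an abelian normal subgroup $B$ lies in $\{\pm1\}$. If $B$ contained an element $b$ lying over $-1$, then it would contain $[b,W]=2W$, which does not commute with $b$. Hence $B\leqslant W$.

It follows that an isomorphism $G\to H$ would map $W$ onto $W$. Since $W$ has a complement in $G$, it would then have one in $H$. This contradicts Proposition \ref{P:nonsplit}.
\hfill$\blacksquare$

\section{Failure of superrigidity for group $C^*$-algebras}

\subsection{Trivializing the theta bundle} We first give a condition on $G$ under which the corner in Proposition \ref{P:corner} is isomorphic to $C^*_r(G)$.

\begin{proposition}\label{P:trivial}
Let $W\lhd G$ be as in Definition \ref{def:twist}. Assume that $G$ contains an internal direct product
\[
L_1\times\dots\times L_n\times\langle y_1\rangle\times\dots\times\langle y_n\rangle\times\F_2
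\]
with $x_i\in[L_i,L_i]$ for all $i$. Then there is a unitary $u\in\cL(G)$ such that $\ad(u)\circ\Theta$ maps $C^*_r(G^\omega)$ onto $C^*_r(G)$.
\end{proposition}

{\it Proof.} The multiplier $j$ is the product of the corresponding multipliers of the planes $\R x_i+\R y_i$. On the $i$th plane choose continuous theta functions $F^i_1,\dots,F^i_{r_i}$ with $\sum_l|F^i_l|^2=1$, and let $p_i$ be the associated projection. We use the products of these functions to define $Y$ and $p$ in \eqref{eq:Y}. Then $p=p_1\otimes\dots\otimes p_n$.

Fix $i$ and write the points of the $i$th plane as $\alpha x_i+\beta y_i$. Then $C^*_r(\langle y_i\rangle)$ is the algebra of continuous $1$-periodic functions of $\alpha$. Similarly, $C^*_r(\langle x_i\rangle)$ is the algebra of continuous $1$-periodic functions of $\beta$, and $u_{x_i}=\ee(\beta)$. Put
\[
f_l(\alpha)(\beta)=\ee(\half\alpha\beta)\,F^i_l(\alpha x_i+\beta y_i).
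\]
By \eqref{eq:theta}, this function is $1$-periodic in $\beta$. So $f_l$ is a continuous path in $C^*_r(\langle x_i\rangle)$, and \eqref{eq:theta} also gives $f_l(1)=u_{x_i}f_l(0)$. Moreover,
\[
\sum_lf_l(\alpha)f_l(\alpha)^*=1\quad\text{and}\quad p_i(\alpha)=\big(f_l(\alpha)^*f_{l'}(\alpha)\big)_{l,l'}.
\]

Since $x_i\in[L_i,L_i]$, the class of $u_{x_i}$ in $K_1(C^*_r(L_i))$ is zero. By Theorem \ref{Th:Z}(3) there is a continuous path $v(\alpha)$, $0\leq\alpha\leq1$, of unitaries in $C^*_r(L_i)\otimes\cZ$ with $v(0)=1$ and $v(1)=u_{x_i}\otimes1$. The column $Z_i(\alpha)=(f_l(\alpha)^*v(\alpha))_l$ takes the same value at $\alpha=0$ and $\alpha=1$. Hence it defines a column $Z_i$ with entries in $C^*_r(L_i)\otimes\cZ\otimes C^*_r(\langle y_i\rangle)$. By construction, $Z_i^*Z_i=1$ and $Z_iZ_i^*=p_i$.

By Theorem \ref{Th:Z}, the algebra $\cZ^{\otimes n}$ embeds unitally into $C^*_r(\F_2)$. Our assumption therefore allows us to view $Z=Z_1\otimes\dots\otimes Z_n$ as a column with entries in $C^*_r(G)$. It satisfies $Z^*Z=1$ and $ZZ^*=p$. Then $u=Z^*Y$ is a unitary of $\cL(G)$, and Proposition \ref{P:corner} gives
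\[
u\,\Theta(C^*_r(G^\omega))\,u^*=Z^*p\,M_r(C^*_r(G))\,pZ=C^*_r(G).
\]
\hfill$\blacksquare$

\subsection{An infinite family of groups} For the rest of this section let $n=2$ and $R=\Z[t]$. Let $\Gamma$ be the principal congruence subgroup of level $3$ in $\Sp_4(\Z)$. Let $\Sigma$ be the kernel of the homomorphism $\EL_4(R)\to\SL_4(\Z/3\Z)$ obtained by setting $t=0$ and reducing modulo $3$.

The group $\Sigma$ is torsion free. Indeed, an element of finite order equals $1$ at $t=0$, by Minkowski's lemma. If it had the form $1+t^dc+O(t^{d+1})$ with $d\geq1$ and $c\neq0$, then its $l$th power would be $1+lt^dc+O(t^{d+1})\neq1$ for all $l\geq1$.

We consider block matrices
\[
g(\gamma,\kappa,\mu,v,a)=\begin{pmatrix}\gamma&\mu&a\\0&\kappa&v\\0&0&1\end{pmatrix},\qquad \gamma\in\Gamma,\quad \kappa\in\Sigma,\quad \mu\in M_4(R),\quad v\in R^4,\quad a\in\half R^4.
\]
Let $G$ be the group of all such matrices with $a\in R^4$. For $k\geq0$ let
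\[
G_k=\big\{g(\gamma,\kappa,\mu,v,a)\,:\,a\in\half t^kb_\gamma+R^4\big\}.
\]
We identify a vector $a\in\half R^4$ with the matrix $g(1,1,0,0,a)$. Conjugation by $g(\gamma,\kappa,\mu,v,a')$ sends it to $\gamma a$. Thus $t^kW$ is a normal subgroup of $G$, on which $G$ acts through $\Gamma$. By \eqref{eq:concrete}, $G_k$ is a group, and it is the twist of $G$ along $t^kW$.

The following normal subgroups are common to $G$ and all the $G_k$:
\[
A=R^4,\qquad N=\{g\in G\,:\,\gamma=1,\ \kappa=1\},\qquad K=\{g\in G\,:\,\gamma=1\}.
\]
We have $G_k/N=\Gamma\times\Sigma$ and $G_k/K=\Gamma$. We write the elements of $N$ as triples $(\mu,v,a)$. Their commutators are given by
\begin{equation}\label{eq:comm}
[(\mu,v,a),(\mu',v',a')]=(0,0,\mu v'-\mu'v).
\end{equation}
Hence $N$ is torsion free and nilpotent, and $A$ is both its center and its commutator subgroup.

\begin{lemma}\label{L:props}
Each group $G_k$ is torsion free, icc, and has property (T).
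\end{lemma}

{\it Proof.} The groups $N$ and $\Gamma\times\Sigma$ are torsion free, hence so is $G_k$.

Let $g\in G_k$ have finite conjugacy class. By Lemma \ref{L:dense}, its image in $\Gamma\times\Sigma$ is trivial, so $g\in N$. The non-zero elements of $N/A$ have infinite $\Sigma$-orbits, so $g\in A$. The non-zero elements of $A$ have infinite $\Gamma$-orbits, so $g=1$.

Since $G_k/K=\Gamma$ has property (T), it remains to show that $K$ has it. The group $K$ has finite index in $\widehat K=N\rtimes\EL_4(R)$, and $A$ is central in $\widehat K$. We have
\[
\widehat K/A=(M_4(R)\oplus R^4)\rtimes\EL_4(R).
\]
The abelian normal subgroup on the right is a direct sum of ten copies of $R^2$. Each of them is normalized by a copy of $\EL_2(R)$ that acts by the standard or the contragredient representation. By Theorem \ref{Th:T}(3), each copy of $R^2$, and hence their sum, has relative property (T) in $\widehat K/A$. The quotient $\EL_4(R)$ has property (T), and therefore so does $\widehat K/A$. As $A=[N,N]$, the groups $\widehat K$ and $\widehat K/A$ have the same abelianization, which is finite. Theorem \ref{Th:T}(4) now shows that $\widehat K$ has property (T).
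\hfill$\blacksquare$

\begin{proposition}\label{P:distinct}
If $G_k\cong G_l$, then $k=l$.
\end{proposition}

{\it Proof.} Let $P_k=\{g\in G_k\,:\,\kappa=1\}$, so that $P_k/N=\Gamma$. We first describe $N$, $A$, $K$ and $P_k$ in terms of the abstract group $G_k$. By Lemma \ref{L:dense}, $N$ is the largest nilpotent normal subgroup of $G_k$. The subgroup $A$ is the center of $N$, and $K$ is the centralizer of $A$ in $G_k$. Since $\Sigma$ has trivial center, $P_k/N$ is the centralizer of $K/N$ in $G_k/N$.

Call a subgroup $B\leqslant A$ \emph{admissible} if it has the following properties:
\begin{enumerate}[(a)]
\item $B$ is normal in $G_k$, and $B=[N,N']$ for some subgroup $N'\leqslant N$;
\item $A/B$ is a free abelian group of finite rank;
\item the surjection $P_k/B\to P_k/N$ splits.
\end{enumerate}
The supremum of the ranks of $A/B$, taken over all admissible $B$, is an isomorphism invariant of $G_k$. The next two claims show that it equals $4k$.

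{\bf Claim 1.} The subgroup $B=t^kA$ is admissible, and $A/B$ has rank $4k$.

{\it Proof of Claim 1.} By \eqref{eq:comm} we have $B=[N,N']$ for $N'=\{(t^k\mu,0,0)\,:\,\mu\in M_4(R)\}$. This gives (a), while (b) and the value of the rank are clear. Since $E$ is a group, $\gamma\mapsto\half b_\gamma$ is a $1$-cocycle modulo $W$. As $t^kW\leqslant B$, the map $\gamma\mapsto g(\gamma,1,0,0,\half t^kb_\gamma)B$ is a homomorphism. This gives (c).
\hfill$\square$

{\bf Claim 2.} If $B$ is admissible, then $A/B$ has rank at most $4k$.

{\it Proof of Claim 2.} By (a) and \eqref{eq:comm}, $B$ is a $\Gamma$-invariant $R$-submodule of $A=W\otimes R$. The group $\Gamma$ spans $M_4(\Q)$ and $A/B$ is torsion free. Hence $B$ is invariant under $M_4(\Z)$. It follows that $B=W\otimes I$ for an ideal $I$ of $R$, and that $R/I$ is free abelian of some finite rank $d$. We have to show that $d\leq k$.

Assume first that $t^k\notin I+2R$. Since $R/I$ is free abelian, there is an additive map $\ell:R\to\Z$ that vanishes on $I$ and takes an odd value at $t^k$. By (c) there is a homomorphism $\Gamma\to P_k/B$ of the form
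\[
\gamma\mapsto g(\gamma,1,\mu(\gamma),v(\gamma),a(\gamma))B.
\]
Multiplying out, we see that $v:\Gamma\to R^4$ is a homomorphism. It is zero, because $\Gamma$ has finite abelianization. Therefore
\[
a(\gamma\gamma')\equiv a(\gamma)+\gamma a(\gamma')\ {\rm mod}\ B.
\]
The map ${\rm id}\otimes\ell:\half W\otimes R\to\half W$ is $\Gamma$-equivariant and vanishes on $B$. So $s(\gamma)=({\rm id}\otimes\ell)(a(\gamma))$ is a $1$-cocycle. Since $a(\gamma)\in\half t^kb_\gamma+A$ and $\ell(t^k)$ is odd, we have $s(\gamma)\in\half b_\gamma+W$. This contradicts Proposition \ref{P:nonsplit}.

Thus $t^k\in I+2R$. Then $R/(I+2R)$, which has $2^d$ elements, is a quotient of $(\Z/2\Z)[t]/(t^k)$. Hence $d\leq k$.
\hfill$\square$

The two claims prove the proposition.
\hfill$\blacksquare$

{\bf Proof of Theorem \ref{Main:C*}.} By Lemma \ref{L:props} and Proposition \ref{P:distinct}, it remains to find a trace preserving $\ast$-isomorphism $C^*_r(G_k)\cong C^*_r(G)$ for each $k$. We apply Proposition \ref{P:trivial} to the normal subgroup $t^kW$ of $G$, with symplectic basis $t^kx_i$, $t^ky_i$, $i=1,2$.

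Let $\epsilon_1,\dots,\epsilon_4$ be the standard basis of columns in $R^4$. For $i=1,2$, let $L_i\leqslant N$ be generated by $(t^kx_i\epsilon_i^{T},0,0)$ and $(0,\epsilon_i,0)$. By \eqref{eq:comm}, $L_i$ is a Heisenberg group whose commutator subgroup is generated by $t^kx_i$, and $L_1$ commutes with $L_2$. The two elementary matrices with entry $3$ in position $(3,4)$, respectively $(4,3)$, generate a free subgroup $\F_2\leqslant\Sigma$. We view it in $G$ as a group of block diagonal matrices. It centralizes $L_1$, $L_2$ and $A$. Comparing matrix entries, we see that the product
\[
L_1\times L_2\times\langle t^ky_1\rangle\times\langle t^ky_2\rangle\times\F_2
\]
is direct.

Proposition \ref{P:trivial} therefore gives a trace preserving $\ast$-isomorphism $\cL(G_k)\to\cL(G)$ that maps $C^*_r(G_k)$ onto $C^*_r(G)$.
\hfill$\blacksquare$

\noindent\emph{Remarks.} The same construction can be carried out with $R=\Z$ and $k=0$. It then gives two torsion free, icc, property (T) lattices in a connected Lie group with isomorphic reduced $C^*$-algebras. They are not isomorphic, because the subgroup $\{\kappa=1\}$ splits over $N$ in $G$ but, by the argument of Claim 2, not in $G_0$.

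\section{Automorphisms of group von Neumann algebras}

In this last section we use two classical facts about a finite index subgroup $\Gamma\leqslant\Sp_{2n}(\Z)$ with $n\geq2$. First, $H^1(\Gamma,V)=0$ \cite[Section 16]{BMS67}. Second, $\Gamma$ acts ergodically on $V$ with Lebesgue measure, by Moore's theorem \cite{Mo66}.

{\bf Proof of Theorem \ref{Main:out}.} We have $\cL(G)=L^\infty(X)\rtimes\Gamma$. The action on $X$ is essentially free, so $L^\infty(X)$ is maximal abelian. The function $\sigma^2$ satisfies
\[
\sigma^2(x+w)=\ee(\omega(w,x))\,\sigma^2(x)\quad\text{for all }w\in W,
\]
and so does $\sigma^2\circ\gamma^{-1}$ for every $\gamma\in\Gamma$. Hence $c_\gamma=\overline\sigma^2\,(\sigma^2\circ\gamma^{-1})$ is a $1$-cocycle with values in the unitary group of $L^\infty(X)$. Let $\Phi$ be the automorphism of $\cL(G)$ that is the identity on $L^\infty(X)$ and sends $u_\gamma$ to $c_\gamma u_\gamma$.

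Assume that $\Phi^k=\ad(u)\circ\Psi$, where $\Psi=\Psi_{\eta,\delta}$. As in the proof of Theorem \ref{Main:lattices}, $W$ is the largest abelian normal subgroup of $G$. So $\delta(W)=W$, and $\Psi$ acts on $L^\infty(X)$ by an affine transformation of $X$. Write $u^*=\sum_\gamma a_\gamma u_\gamma$ and choose $\gamma$ with $a_\gamma\neq0$. For $f\in L^\infty(X)$ we have $\Psi(f)u^*=u^*f$, and hence $\Psi(f)a_\gamma=(f\circ\gamma^{-1})a_\gamma$. Two affine transformations of $X$ that agree on a set of positive measure are equal. Thus $\Psi$ and $\ad(u_\gamma)$ agree on $L^\infty(X)$.

After composing $\delta$ with an inner automorphism and changing $u$ accordingly, we may therefore assume that $\Psi$ is the identity on $L^\infty(X)$. Then $u\in L^\infty(X)$, and $\delta(\gamma)=(d(\gamma),\gamma)$ for a $1$-cocycle $d:\Gamma\to W$. Since $H^1(\Gamma,V)=0$, there is $s\in V$ with $d(\gamma)=s-\gamma s$ for all $\gamma\in\Gamma$. Evaluating $\Phi^k=\ad(u)\circ\Psi$ at $u_\gamma$ gives
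\[
c_\gamma^k=\eta(\gamma)\,\chi_{s-\gamma s}\,u\,(\overline u\circ\gamma^{-1}).
\]
Equivalently, the function $F=\sigma^{2k}u\chi_s$ on $V$ satisfies $F\circ\gamma^{-1}=\eta(\gamma)F$ almost everywhere.

The kernel of $\eta|_\Gamma$ has finite index in $\Gamma$, so it acts ergodically on $V$. Hence $F$ is almost everywhere equal to a constant of modulus one. On the other hand, for every $w\in W$ and almost every $x\in V$,
\[
F(x+w)=\ee\big(k\,\omega(w,x)+\omega(s,w)\big)F(x).
\]
This forces $k=0$.
\hfill$\blacksquare$

\end{document}
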